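# Integral Discriminants in the Functional Limit

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The integral discriminant $\int e^{-S}$ of a form $S$ of degree $r>2$ has no Gaussian part to expand around. We determine its behaviour when the number of variables tends to infinity and it becomes a functional integral. The action is $S=\sum_x V(\nabla\phi(x))$ on a discrete torus of any dimension, where $V$ is any convex positive definite form or, more generally, any coercive convex polynomial. We prove that the logarithm of the integral and all correlators have complete asymptotic expansions in the size of the torus. The leading shape dependence is a zeta-regularized determinant, and every further term is a finite sum of Feynman diagrams of a local effective action. Thus effective field theory holds to all orders, with no smallness assumption on the interaction. In two dimensions we compute the first non-Gaussian correction in terms of Eisenstein series.

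**Contents.** 1 Introduction. 2 Ward identities. 3 Non-perturbative bounds. 4 Integral discriminants. 5 Conclusion.

## 1 Introduction

A functional integral is a limit of ordinary integrals in a growing number of variables. A basic example is a massless field on a torus. Let $\Lambda\subset\mathbb Z^d$ be a sublattice of index $n=N^d$, let $\mathbb T=\mathbb Z^d/\Lambda$, and let $\nabla\phi(x)$ be the vector with components $\phi(x+e_i)-\phi(x)$. Put

$$
J(\Lambda)=\int e^{-S(\phi)}\prod_{x\neq0}d\phi(x),\qquad S(\phi)=\sum_{x\in\mathbb T}V(\nabla\phi(x)),\qquad\phi(0)=0. \tag{1}
$$

If $V=A/2$ is a quadratic form, the Fourier transform evaluates (1). Its limit is governed by the determinant

$$
\det A_\Lambda=e^{-\zeta'(0)},\qquad \zeta(z)=\sum_{k\in\Lambda^*\setminus0}A(k)^{-z},\qquad\Lambda^*=\{k:\ k\cdot\Lambda\subset2\pi\mathbb Z\}.
$$

Now take a form of degree $r>2$, say $V(u)=u_1^4+\dots+u_d^4$. Then (1) is the *integral discriminant* $J_{n-1|r}(S)$. Morozov and Shakirov [1] calculated several such integrals in two and three variables. They singled out the passage to functional integrals as the most interesting open problem, and returned to it in [2]. Ordinary perturbation theory is of no help: there is no quadratic term, and a constant in front of $S$ can be scaled away.

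We solve this problem, to all orders in $1/N$, for convex actions of the form (1). Call $V$ *admissible* if it is

- a convex polynomial which tends to $+\infty$ at infinity, or
- a smooth function with $V''\ge c>0$ whose derivatives of order $\ge2$ are bounded.

The first class contains all convex positive definite forms. Throughout, $d\ge1$, and the *shape* $\Omega=\Lambda/N$ stays in a fixed compact set of unimodular lattices. The *surface tension* is $\sigma(u)=-\lim n^{-1}\log J$, computed with $V(u+\cdot)$ in place of $V$.

**Theorem.** *Let $V$ be admissible. Then $\sigma$ exists and is smooth. If $\sigma_j$ is its $j$-th derivative at $0$, the form $A(k)=\sigma_2[k,k]$ is positive definite, and the following hold for every $M\ge1$ and $\epsilon>0$.*

*(i) There are polynomials $c_m$ in $\log N$, with coefficients continuous in $\Omega$, such that*

$$
\boxed{\ \log J(\Lambda)=-n\,\sigma(0)+\frac12\log\frac{n}{2\pi\det A_\Lambda}+\sum_{m=1}^{M-1}\frac{c_m(\Omega,\log N)}{N^m}+O(N^{-M+\epsilon})\ } \tag{2}
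$$

*(ii) Let $\varphi(p)=N^{-1-d/2}\sum_xe^{-ip\cdot x/N}\phi(x)$. For $j\ge2$ and bounded $p_i\in\Omega^*\setminus0$ with zero sum, the connected correlators (cumulants) satisfy*

$$
\langle\varphi(p_1);\dots;\varphi(p_j)\rangle=N^{-d(j-2)/2}\Big(\sum_{m=0}^{M-1}\frac{c_{j,m}(\Omega,p,\log N)}{N^m}+O(N^{-M+\epsilon})\Big), \tag{3}
$$

*where the $c_{j,m}$ are again polynomials in $\log N$.*

*(iii) There are couplings $g_{j,m}$, $m\ge j\ge2$, independent of $\Lambda$. Each is a symmetric homogeneous polynomial of degree $m$ in $j$ momenta with zero sum, and $g_{j,j}=(-i)^j\sigma_j[k_1,\dots,k_j]$. Give $g_{j,m}$ the weight $m-j+d(j-2)/2$. Then the coefficient of $N^{-\mu}$ in (2) or (3) is a polynomial of weight $\mu$ in the couplings of positive weight, and this polynomial depends on $V$ only through $A$. It is the sum of the renormalized Feynman diagrams (28), (30). In particular, $c_{j,0}$ is the sum of trees with vertices $-g_{i,i}$ and lines $1/A$.*

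In the language of physics, (1) is equivalent to all orders to the perturbative theory with action $\int\sigma(\nabla\phi)$ plus local terms with higher derivatives. This is what the effective field theory of Weinberg and Symanzik [3] predicts. For fluctuating interfaces, the two-loop prediction was worked out in [4]. We derive it from the microscopic model in Section 4.4.

Earlier rigorous results without a small parameter concern the leading order. The Gaussian scaling limit is known for uniformly convex potentials [5] and for a class of non-convex ones [6]. In the uniformly convex case the surface tension was constructed in [7] and shown to be $C^2$ in [8]. For degenerate potentials such as $u^4$ there are fluctuation bounds and a hydrodynamic limit [9]. Finite-size corrections have been established for Gaussian fields [10] and for weak perturbations of the Ising model [11]. Constructive renormalization of gradient models [12] requires a weak interaction.

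Our proof uses the flow equations of Polchinski and Wetterich, in the manner of perturbative renormalization theory [13]. These equations form an infinite chain. The main new step is a bound, valid at any coupling, which shows that finitely many of them suffice at each order.

## 2 Ward identities

As in [1], a Ward identity means a differential equation for an integral as a function of its parameters. Our parameter is a mass given to the long waves.

**The regulated integral.** Fix a smooth radial function $0\le\chi\le1$, equal to $1$ near $0$ and supported in the unit ball. For $\ell\ge1$ let $Q$ be the Fourier multiplier $Q(k)=\ell^{-2}\chi(\ell k)^2$, $k\in[-\pi,\pi]^d$. Put

$$
Z_\ell(h)=\int_{\mathbb R^{\mathbb T}}e^{-S(\phi)-\frac12(\phi,Q\phi)+(h,\phi)}d\phi,\qquad Z_\ell=Z_\ell(0)=\ell\sqrt{2\pi/n}\;J_\ell . \tag{4}
$$

The constant mode of $\phi$ is an independent Gaussian variable, and $J_\ell$ is the integral over the other modes. At $\ell=\ell_*=C_*N$, with $C_*$ large, $Q$ vanishes on these modes. Hence $J_{\ell_*}=J$.

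**Flow equations.** A dot denotes $\partial/\partial\ell$. Differentiating (4) gives

$$
\dot Z_\ell(h)=-\tfrac12(\partial_h,\dot Q\,\partial_h)Z_\ell(h). \tag{5}
$$

Let $\hat\phi(k)=\sum_xe^{-ik\cdot x}\phi(x)$ and $W_j=n^{-1}\langle\hat\phi(k_1);\dots;\hat\phi(k_j)\rangle_\ell$, where $\sum k_i=0$. Write $\int_q$ for $n^{-1}\sum_q$. Since $W_1=0$, the Taylor coefficients of (5) read

$$
\dot W_j=-\frac12\int_q\dot Q(q)W_{j+2}(k,q,-q)-\frac12\sum_{0<|I|<j}\dot Q(k_I)W_{|I|+1}W_{j-|I|+1}.
$$

Here $I\subset\{1,\dots,j\}$ and $k_I=\sum_{i\in I}k_i$. The last two factors carry the momenta in $I$ and in its complement.

Put $G=W_2$. Define the vertices by $L_2=\Sigma=G^{-1}-Q$ and $L_j=-W_j/\prod G(k_i)$ for $j\ge3$. All of them vanish when one momentum is zero. With $H=-\dot QG^2$, substitution gives $n^{-1}\partial_\ell\log Z_\ell=-\frac12\int_q\dot QG$ and

$$
\boxed{\begin{aligned}\dot\Sigma(k)&=\frac12\int_qH(q)L_4(k,-k,q,-q),\\ \dot L_j&=\frac12\int_qH(q)L_{j+2}(k,q,-q)-\frac12\sum_{2\le|I|\le j-2}H(k_I)L_{|I|+1}L_{j-|I|+1}+L_j\sum_iG(k_i)\dot\Sigma(k_i),\quad j\ge3.\end{aligned}} \tag{6}
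$$

**What has to be bounded.** For quadratic $V$ the system is trivial: $\Sigma$ does not depend on $\ell$ and the other vertices vanish. In general $L_j$ is driven by $L_{j+2}$, and the system does not close. Pass to the natural units

$$
\gamma_j(\ell,p)=\ell^{-\beta_j}L_j(\ell,p/\ell),\qquad\beta_j=d(j-2)/2-j. \tag{7}
$$

We will show that each additional leg of $\gamma_j$ costs a fixed power of $\ell$.

## 3 Non-perturbative bounds

**Conventions.** Here $N$ is large and $1\le\ell\le\ell_*$. We write $|x|$ for the distance on $\mathbb T$ and $\|\cdot\|$ for the Euclidean norm of a field.

The relation $X\prec Y$ means $(\mathbb E|X|^m)^{1/m}\le C_{m,\epsilon}N^\epsilon Y$ for all $m$ and $\epsilon$. It is preserved by products and by maxima over $N^C$ variables. A quantity is *negligible* if it is $\prec N^{-K}$ for every $K$. An event is *overwhelming* if its complement has negligible probability. For functions of $(\ell,p)$, the symbol $O(\ell^{-\nu+})$ means $O(\ell^{-\nu+\epsilon})$ for every $\epsilon$, locally uniformly in $p$ and with all $p$-derivatives.

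All constants are uniform when $V$ is replaced by $V(u+\cdot)$ with bounded $u$, or by a convex combination of this with $|\cdot|^2/2$.

Besides Gaussian concentration, we use three standard facts [14].

- For a log-concave probability measure, the $L^m$ norm of a linear function is at most $C_m$ times its $L^1$ norm.
- Such a measure satisfies the Poincaré inequality with some finite constant.
- A polynomial of degree $\le g$ on $\mathbb R^d$ with coefficient norm $1$ has modulus below $\delta$ with standard Gaussian probability at most $C_{d,g}\delta^{1/g}$.

**Proposition.** *There is $\alpha\in(0,1/4]$ such that, for $j\ge2$ and bounded $p$,*

$$
\boxed{\ \gamma_j(\ell,p)\prec\ell^{-\alpha(j-2)},\qquad\ell^{-2}G(\ell,p/\ell)\prec1\ } \tag{8}
$$

*As $N\to\infty$, the functions $L_j$ and $G$ converge to smooth functions of the momenta. The limits satisfy (6) with $\int_q=\int dq/(2\pi)^d$, and for them the left sides of (8) are $O(\ell^{-\alpha(j-2)+})$ and $O(\ell^{0+})$. For $\ell\le N^{1-\epsilon}$ they differ negligibly from their values on the torus.*

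The proof occupies this section. It couples Langevin dynamics as in [7], but in the Fourier-accelerated form of [15]. Degeneracy is removed by averaging in time, an idea from [16, 9]. Weighted singular integrals were used in [17] to bound a third cumulant in the uniformly convex case.

**The projector.** Put $\xi=D\phi=(\nabla\phi,Q^{1/2}\phi)$ and $U(u,z)=V(u)+z^2/2$. Then $\xi$ has the log-concave density proportional to $e^{-\sum_xU(\xi(x))}$ on the image of $D$. Let $P$ be the orthogonal projector onto this image.

The symbol of $D$ has size comparable to $|k|+1/\ell$. Hence the $m$-th derivatives of the symbol $DD^*/|D|^2$ of $P$ are $O((|k|+1/\ell)^{-m})$. Dyadic decomposition, periodization and the Mikhlin multiplier theorem give

$$
|P(x)|\le C_K(1+|x|)^{-d}(1+|x|/\ell)^{-K},\qquad\|P\zeta\|_s\le C_s\|\zeta\|_s\quad(1<s<\infty). \tag{9}
$$

The law of $\xi$ is stationary for

$$
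d\xi_t=-PU'(\xi_t)\,dt+\sqrt2\,P\,dB_t, \tag{10}
$$

where the $B(x)$ are independent Brownian motions in $\mathbb R^{d+1}$. Solutions of (10) will be started from this law.

**Moments.** Integration by parts gives $\mathbb E\sum_x\xi\cdot U'(\xi)=n$. Also $\xi\cdot U'(\xi)\ge U(\xi)-U(0)\ge c|\xi|-C$. By translation invariance $\mathbb E|\xi(x)|\le C$, so all moments of $\xi(x)$ are bounded. By (9) and translation invariance, so are all moments of the drift $PU'(\xi)(x)$. Therefore

$$
\mathbb E\sup_{0\le t\le1}|\xi_t(x)|^m\le C_m. \tag{11}
$$

**Non-degeneracy.** There is a Lipschitz function $0\le\lambda\le1$ such that $U''\ge\lambda$ and

$$
\omega(x)=\Big(\int_0^1\lambda(\xi_t(x))\,dt\Big)^{-1}\quad\text{satisfies}\quad\mathbb E\,\omega(x)^m\le C_m. \tag{12}
$$

Only polynomial $V$ needs an argument. The image of $V'$ contains a ball, so $\Pi=\det V''\ge0$ is a nonzero polynomial, of degree at most some $g\ge1$. Take $\lambda=c\,\Pi(u)(1+|u|^2)^{-C}$.

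The process $u_t=\nabla\phi_t(x)$ is a Brownian motion with drift. Its covariance is uniformly non-degenerate, because $|D(k)|\le C$. Let $\delta$ be small. Outside an event of probability $O(\delta^K)$, for any $K$, we have $|u_t|\le1/\delta$ on $[0,\delta]$, and the drift has $L^2[0,\delta]$ norm at most $1$. Stop the drift when this norm reaches $1$, and remove it by Girsanov's theorem. By Cauchy–Schwarz, this costs a constant and a square root in probabilities.

Cut $[0,\delta]$ into $m$ equal intervals. If $|y|\le1/\delta$ and $\delta/2m\le t\le\delta/m$, the polynomial $\Pi(y+\sqrt t\,\cdot)$ has coefficient norm at least $c_m\delta^{3g/2}$. If the integral of $\Pi$ over one interval is below $\delta^{3g+1}$, then $\Pi\le4m\delta^{3g}$ on half of the second half of that interval. For Brownian motion started at $y$, this has probability at most $C_m\delta$. By the Markov property, it happens on all $m$ intervals, with $|u_t|\le1/\delta$, with probability $O(\delta^m)$. Thus $\mathbb P(\omega>\delta^{-C})=O(\delta^{m/2})$ with $C$ independent of $m$. This proves (12).

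**The linearized equation.** For $\zeta$ in the image of $P$ consider

$$
\partial_t\zeta=-Pa\zeta,\qquad c\,\lambda(\xi_t(x))\le a_t(x)\le C(1+|\xi_t(x)|+|\xi'_t(x)|)^C. \tag{13}
$$

Here $a_t(x)$ is a symmetric matrix and $\xi,\xi'$ are solutions of (10). Let $\mathcal U(t,t')$ be the propagator of (13). Everything below about $[0,1]$ applies to any unit time interval.

Put $e(x)=\int_0^1\zeta\cdot a\zeta\,dt$. Since $\min_t|\zeta_t(x)|^2\le C\omega(x)e(x)$,

$$
\sup_{t\le1}|\zeta_t(x)|\le C\sqrt{\omega(x)e(x)}+\int_0^1|Pa\zeta|(x)\,dt. \tag{14}
$$

For a weight $N^{-C}\le\theta(x)\le1$ put $\mathcal E=\sum\theta^2e$. Then

$$
\|\theta\zeta_1\|^2-\|\theta\zeta_0\|^2=-2\mathcal E-2\int_0^1([P,\theta^2]\zeta,a\zeta)\,dt. \tag{15}
$$

Call $\theta$ *good* if $\|\theta P\theta^{-1}\|\le C$ and if, on an overwhelming event, the last integral has modulus at most $\mathcal E/2$ for all solutions $\zeta$. For a good weight and every $K$,

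$$
\|\theta\,\mathcal U(t,t')\,\theta^{-1}\|\prec(1+t-t')^{-K}. \tag{16}
$$

Indeed, $\Theta=\max_x(\omega+\sup_t|a|)\prec1$, and (14) gives $\sup_t\|\theta\zeta_t\|^2\le C\Theta\mathcal E$. By (15), $\mathcal E\le\|\theta\zeta_0\|^2$ and $\|\theta\zeta_1\|^2\le(1-c/\Theta)\|\theta\zeta_0\|^2$. Over $m$ intervals the contraction factor is at most $e^{-cm/\bar\Theta}\le C_K(\bar\Theta/m)^K$, where $\bar\Theta\prec1$ is the average of the $\Theta$'s. For $\theta=1$ there is no exceptional event, and (16) follows. For other weights the exceptional event has probability $(m+1)$ times a negligible number. On it we use $N^C$ times the bound for $\theta=1$.

**Locality.** Let $X\subset\mathbb T$. Suppose that the noises of $\xi$ and $\xi'$ agree within distance $\ell N^{2\epsilon}$ of $X$. Then

$$
\max_{x\in X}|\xi_t(x)-\xi'_t(x)|\ \text{ is negligible, uniformly for }\ N^\epsilon\le t\le N^\epsilon+1. \tag{17}
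$$

To see this, put $Y=\sqrt2P(B-B')$. The field $\zeta=\xi-\xi'-Y$ solves $\partial_t\zeta=-Pa\zeta-PaY$, where $a$ is the average of $U''$ on the segment $[\xi,\xi']$. This $a$ satisfies (13), because a nonnegative polynomial of bounded degree on a segment is at most $C$ times its average.

Take $\theta=(1+\operatorname{dist}(x,X)/\ell N^\epsilon)^{-K}$. The kernel bound (9) gives $\|\theta P\theta^{-1}\|\le C$ and $\|\theta^{-1}[P,\theta^2]\theta^{-1}\|\le CN^{-\epsilon}$. So the integral in (15) is at most $CN^{-\epsilon}\Theta\mathcal E$, and $\theta$ is good. Moreover $\|\theta Y\|\prec N^{C-K\epsilon}$. Since $K$ is arbitrary, Duhamel's formula and (16) give (17). The proof also applies when one solution is the periodic lift of a solution on a smaller torus, since a lift satisfies (10)–(12) with periodic noise.

**The infinite lattice.** Let $\kappa$ be a joint cumulant of functions of $\xi(x_1),\dots,\xi(x_j)$ with polynomially bounded gradients. Let $R$ be the diameter of the set $\{x_i\}$.

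If $R\ge\ell N^\epsilon$, then $\kappa$ is negligible. Indeed, the points split into two distant groups. For each group, keep the noise near it, and resample the initial value and the rest of the noise. The two resulting solutions are independent, and (17), with a smaller $\epsilon$, compares them with $\xi$.

If $\ell,R\le N^{1-\epsilon}$, then by (17) $\kappa$ changes negligibly when $\mathbb T$ is replaced by a cubic covering torus of side at most $N^C$. Any two tori of polynomially related sizes have such a common cover. By telescoping, $\kappa$ differs negligibly from a limit $\kappa^\infty$. Using a torus of side about $R^2$, we get

$$
|\kappa^\infty|\le C_{K,\epsilon}R^{-K}\qquad\text{for }R\ge\ell^{1+\epsilon}. \tag{18}
$$

So the $W_j$ have smooth limits, and the integrated flow equations pass to the limit.

Now interpolate linearly between $V$ and $|\cdot|^2/2$. The derivative of $n^{-1}\log Z_\ell$ along this path is a one-site expectation. At the Gaussian end, Poisson summation applies to $\sum_k\log|D(k)|^2$. Hence there is a number $f_\ell$ such that

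$$
\log Z_\ell+nf_\ell\ \text{ is negligible for }\ell\le N^{1-\epsilon},\qquad\dot f_\ell=\frac12\int_q\dot QG. \tag{19}
$$

**Concentration.** From now on $a=U''(\xi)$. Let $\rho=N^\epsilon$, and let $\mathcal M[F]$ be the largest average of $F$ over a ball of radius at least $\rho$. There is $C_0$, *independent of $\epsilon$*, such that on an overwhelming event

$$
\mathcal M[\omega^{2d}]\le C_0,\qquad\int_0^1\mathcal M[|a_t|^{2d}]\,dt\le C_0. \tag{20}
$$

Take $\delta\ll\epsilon$ and, by stationarity, work on the time interval $[N^\delta,N^\delta+1]$. Let $F$ be the average of $\min(\omega,N^\delta)^{2d}$ over one ball. By (12), $\mathbb EF\le C$, and the truncation has no effect on an overwhelming event.

By convexity, adding $\int v\,dt$ to $B$ moves $\xi_t$ by at most $\sqrt2\int\|v\|dt$. So, for fixed $\xi_0$, $F$ is a Lipschitz function of the noise with constant $N^{C\delta}\rho^{-d/2}\le N^{-\epsilon/4}$. By Gaussian concentration, $F-\mathbb E[F|\xi_0]\prec N^{-\epsilon/4}$. By (17), applied with $X=\mathbb T$ and independent initial values, $\mathbb E[F|\xi_0]-\mathbb EF$ is negligible. Taking the maximum over balls gives the first bound.

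The same argument for a truncated power of $1+|\xi_t|$ gives $(\mathcal M[|a_t|^{2d}]-C)_+\prec N^{-\epsilon/4}$ for each $t$. Integration in $t$ gives the second bound.

**Power weights.** We claim that $\theta=(1+|x-y|/\rho)^{-\alpha}$ is good for some $\alpha\in(0,1/4]$ independent of $\epsilon$ and $y$.

Let $\rho_i=2^i\rho$, $X_0=\{|x-y|<\rho\}$ and $X_i=\{\rho_{i-1}\le|x-y|<\rho_i\}$. Define $s$ by $1/s=1/2+1/(4d)$, and put

$$
z_i(\zeta)=2^{-i\alpha}\rho_i^{-1/4}\|\zeta1_{X_i}\|_s,\qquad[\zeta]^2=\sum_iz_i(\zeta)^2.
$$

With constants independent of $\alpha$ and $\rho$,

$$
[\sqrt F\zeta]\le C\mathcal M[F^{2d}]^{1/(4d)}\|\theta\zeta\|,\qquad[P\zeta]\le C[\zeta],\qquad|([P,\theta^2]\zeta,\zeta')|\le C\alpha[\zeta][\zeta']. \tag{21}
$$

The first inequality is Hölder's. For the other two, split $P$ into blocks $X_i\times X_j$.

For $|i-j|\le1$, the block of $P$ is bounded by (9). The kernel of the commutator is at most $C\alpha4^{-i\alpha}\rho_i^{-1}(1+|x-x'|)^{1-d}$, with $|x-x'|\le C\rho_i$. Its norm with exponent $2d/(2d-1)$ is at most $C\alpha4^{-i\alpha}\rho_i^{-1/2}$. Young's inequality then bounds the block by $C\alpha z_i(\zeta)z_j(\zeta')$.

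For $|i-j|\ge2$, use

$$
|P|\le C\max(\rho_i,\rho_j)^{-d},\quad|\theta^2(x)-\theta^2(x')|\le C\alpha|i-j|4^{-\alpha\min(i,j)},\quad\|\zeta1_{X_i}\|_1\le C2^{i\alpha}\rho_i^{d/2}z_i(\zeta).
$$

Acting on the sequence $(z_i)$, the blocks of $P$ are then bounded by $C2^{-(d/2-\alpha)|i-j|}$. Those of the commutator have an extra factor $\alpha|i-j|$. Summation proves (21). The same splitting with $s=2$ gives $\|\theta P\theta^{-1}\|\le C$.

On the event (20), the first inequality of (21) gives $\int_0^1[a\zeta]\,dt\le C\mathcal E^{1/2}$. Then (14) gives $\sup_t[\zeta_t]\le C\mathcal E^{1/2}$. So the integral in (15) is at most $C\alpha\mathcal E$, with $C$ independent of $\epsilon$. A small $\alpha$ proves the claim.

Now put $\|\zeta\|_*=\max_y\|(1+|\cdot-y|)^{-\alpha}\zeta\|$. This weight differs from $\theta$ by a factor at most $N^\epsilon$, and $\epsilon$ is arbitrary. Also $\|\zeta\|_*\ge\max|\zeta|$. Hence

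$$
\|\mathcal U(t,t')P\|_{*\to*}\prec(1+t-t')^{-2},\qquad\|\zeta\zeta'\|_*\le\|\zeta\|_*\|\zeta'\|_*. \tag{22}
$$

**Cumulants.** Let $h_1,\dots,h_j$ be fields bounded by $1$ and supported in one ball of radius $b\ge1$. Then, for $j\ge2$,

$$
\langle(h_1,\xi);\dots;(h_j,\xi)\rangle\prec b^{\,dj/2-\alpha(j-2)}. \tag{23}
$$

Add the drift $h=\sum_{i\ge2}s_iPh_i$ to (10), keeping the initial value. For $I\subset\{2,\dots,j\}$, let $\zeta_I$ be the derivative of the solution in the variables $s_i$, $i\in I$, at $s=0$. It starts from zero and solves $\partial_t\zeta_I=-Pa\zeta_I+PF_I$. Here $F_{\{i\}}=h_i$, and for larger $I$

$$
F_I=-\sum U^{(m+1)}(\xi)[\zeta_{I_1},\dots,\zeta_{I_m}],
$$

summed over partitions of $I$ into $m\ge2$ parts. By (11), (22) and induction, $\|\zeta_I\|_*\prec\prod_{i\in I}\|h_i\|_*$ uniformly in time. Now $\|h_i\|_*\le Cb^{d/2-\alpha}$ and $|(h_1,\zeta)|\le Cb^{d/2+\alpha}\|\zeta\|_*$. So $\mathbb E(h_1,\zeta_{\{2,\dots,j\}}(t))$ obeys the bound in (23).

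It remains to show that this expectation tends to the cumulant as $t\to\infty$ with $N$ fixed. Let $\mathcal L$ be the generator of (10), and let $\psi_t=e^{t(\mathcal L+h\cdot\partial)}(h_1,\cdot)$. For small complex $s$, the Poincaré inequality for the stationary law gives $\partial_t\operatorname{Var}\psi_t\le-\mathbb E|\partial\psi_t|^2$, and hence exponential decay. Also $\partial_t\mathbb E\psi_t=\mathbb E\,h\cdot\partial\psi_t$. So the holomorphic functions $s\mapsto\mathbb E\psi_t$ converge uniformly near $0$, together with their derivatives. For real $s$ the limit is the mean of $(h_1,\xi)$ in the measure tilted by $e^{(h,\xi)}$. This proves (23).

**End of the proof.** Let $\hat\kappa_j$ be the Fourier transform of the $j$-th cumulant of $\xi$. Take $b=\min(\ell N^\epsilon,\operatorname{diam}\mathbb T)$. Apply (23) to plane waves, cut off to a ball of radius $b$ for $h_1$ and of radius $2b$ for the others. Divide by the volume of the smaller ball. By locality the result is $\hat\kappa_j$ up to a negligible error, so $\hat\kappa_j\prec\ell^{(d/2-\alpha)(j-2)}$.

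For the infinite lattice use a torus of side about $\ell^2$. This gives the same bound, with loss $\ell^\epsilon$, at all real momenta. By (18), $\hat\kappa_j$ is a trigonometric polynomial of degree $\ell^{1+\epsilon}$ plus an error which is $O(\ell^{-K})$ with all derivatives. By Bernstein's inequality each derivative costs $\ell^{1+\epsilon}$.

Finally, for $h$ in the image of $P$, integration by parts gives $\mathbb E(h,\xi)(h,U')=\|h\|^2$ and $\mathbb E(h,U')^2=\mathbb E(h,U''h)\le C\|h\|^2$. Hence $G\ge c|D(k)|^{-2}$. Since $\hat\phi=D^*\hat\xi/|D|^2$, and $|D(p/\ell)|$ is comparable to $1/\ell$, the Proposition follows. ∎

## 4 Integral discriminants

### 4.1 The case of the infinite lattice

In this subsection all vertices are those of the infinite lattice. We say that $y(\ell,p)$ has an *expansion to order $\nu$* if

$$
y=\sum_{0\le\mu<\nu}\ell^{-\mu}y_\mu(p,\log\ell)+O(\ell^{-\nu+}),
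$$

where $\mu\in\frac12\mathbb Z$ and $y_\mu$ is smooth in $p$ and polynomial in $\log\ell$. In the units (7), the flow reads

$$
(\ell\partial_\ell+p\cdot\partial_p+\beta_j)\gamma_j=\mathcal F_j. \tag{24}
$$

For bounded $p$ and large $\ell$, $\mathcal F_j$ is the right side of (6) with $L_j$, $G$, $\dot Q$ replaced by $\gamma_j$, $(\gamma_2+\chi^2)^{-1}$, $(p\cdot\partial_p-2)\chi^2$. All loop momenta lie in the unit ball.

**Integration of the flow.** *If $\mathcal F_j$ has an expansion to order $\nu$, so does $\gamma_j$.* Indeed,

$$
\gamma_j(\ell,p)=\ell^{-\beta_j}L_j(1,p/\ell)+\int_{1/\ell}^1t^{\beta_j-1}\mathcal F_j(t\ell,tp)\,dt.
$$

The first term is expanded by Taylor's formula. For the integral, fix $m_0>\nu+|\beta_j|$. Split each term of $\mathcal F_j$, and its error, into a Taylor polynomial in $p$ of degree below $m_0$ and a remainder.

The remainders gain a factor $t^{m_0}$. For the explicit terms we may therefore extend the integral to $t=0$, at a cost $O(\ell^{-\nu})$. The error contributes $O(\ell^{-\nu+})$.

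A Taylor monomial of degree $m$ with coefficient $b(\ell)$ contributes the coefficient $\ell^{-\beta_j-m}\int_1^\ell t^{\beta_j+m-1}b(t)\,dt$. Powers and logarithms integrate explicitly. An error $b=O(t^{-\nu+})$ gives $O(\ell^{-\nu+})$, plus a constant multiple of $\ell^{-\beta_j-m}$ if $\beta_j+m<\nu$. Growing powers of $\ell$ are excluded by the Proposition, and the claim follows.

**Closing the chain.** By the Proposition, $\mathcal F_2=O(\ell^{-2\alpha+})$. The computation just made gives $\gamma_2=A(p)+O(\ell^{-2\alpha+})$ for some quadratic form $A$. The Proposition also gives $\gamma_2+\chi^2\ge c_\epsilon\ell^{-\epsilon}$ for every $\epsilon$. Hence $A+\chi^2>0$ everywhere, and $A$ is positive definite. So the rescaled $G$ and $H$ have expansions to the same order as $\gamma_2$.

Suppose that every $\gamma_j$ has an expansion to order $\nu+\alpha(j-2)$. For $\nu=0$ this is the Proposition. We raise $\nu$ by $2\alpha$, successively for $j=2,3,\dots$. Consider the three terms in (6).

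- The term with $\gamma_{j+2}$ has an expansion to order $\nu+\alpha j$, as required.
- The tree term contains only vertices with fewer legs, which have already been improved. Their values of $j-2$ add up to that of $\gamma_j$.
- The last term contains $\mathcal F_2=O(\ell^{-2\alpha+})$, which supplies the gain.

Integrating the flow completes the step. Therefore, to all orders,

$$
\boxed{\ \gamma_j(\ell,p)\sim\sum_\mu\ell^{-\mu}\gamma_{j,\mu}(p,\log\ell),\qquad\gamma_{2,0}=A\ } \tag{25}
$$

By (24), $\ell\partial_\ell\gamma_j$ also has an expansion, so the series (25) solve (24) formally. By (19), $f_\ell$ has a limit $f$, and $\ell^d(f_\ell-f)$ has an expansion to all orders. The leading term of $f_\ell-f$ is $\frac12\int_q\log(1+Q/A)$.

**Small momenta.** Let $f_\ell(u)$ be $f_\ell$ for the potential $V(u+\cdot)$. Then

$$
L_j(\ell,k)=(-i)^jf_\ell^{(j)}(0)[k_1,\dots,k_j]+O(|k|^{j+1}). \tag{26}
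$$

To prove this, let $\mathcal V(v)$ be $-\log Z_\ell$ with $\nabla\phi(x)$ replaced by $\nabla\phi(x)+v(x)$. Its derivatives in $v$ are sums of cumulants of derivatives of $V$. By (18) their Fourier transforms have smooth limits. At zero momentum these limits equal $f_\ell^{(j)}$, because the convergence is locally uniform in $u$. On the other hand, a shift of $\phi$ gives

$$
\mathcal V(\nabla\psi)=\tfrac12(\psi,Q\psi)-\log Z_\ell(Q\psi).
$$

The $j$-th derivative of the right side along the waves $e^{-ik_i\cdot x}$, divided by $n$, is $L_j\prod_i(QG)(k_i)$ for $j\ge3$ and $\Sigma\,QG$ for $j=2$. Since $QG=1$ at $k=0$, we obtain (26).

**Couplings.** The coefficient of $\ell^{-\mu}$ in (24) is

$$
(\partial_{\log\ell}+p\cdot\partial_p-m)\gamma_{j,\mu}=\mathcal F_{j,\mu},\qquad m=\mu-\beta_j. \tag{27}
$$

The right side involves only $\gamma_{j+2,\mu}$ and coefficients of order below $\mu$. For fixed $\mu$, the Proposition shows that $\gamma_{j,\mu}=0$ for large $j$. So (27) is a recursion, upwards in $\mu$ and downwards in $j$.

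The solutions of the homogeneous equation which are smooth in $p$ and polynomial in $\log\ell$ are the homogeneous polynomials of degree $m$ in $p$. Define $g_{j,m}$ as the Taylor term of degree $m$ of $\gamma_{j,\mu}(p,0)$. Then $\gamma_{j,\mu}$ is a linear function of $g_{j,m}$ and $\mathcal F_{j,\mu}$. By induction it is a polynomial of weight $\mu$ in the couplings, and this polynomial depends on $V$ only through $A$. This recursion is the flow-equation definition of renormalized perturbation theory [13].

By (26), $g_{j,m}=0$ for $m<j$. The same induction then shows that $\gamma_{j,\mu}=0$ unless $\mu-d(j-2)/2$ is a nonnegative integer. At the lowest order $\mu=d(j-2)/2$, only the tree term enters $\mathcal F_{j,\mu}$, and it vanishes to order $j+2$ at $p=0$. So the Taylor term of degree $j$ contains no logarithm.

By (26), $(-i)^jf_\ell^{(j)}(0)[k_1,\dots,k_j]$ therefore tends to $g_{j,j}$. Taking the $k_i$ proportional to each other recovers the tensor $f_\ell^{(j)}(0)$. All estimates are locally uniform in $u$. Hence $f(u)=\lim f_\ell(u)$ is smooth, $g_{j,j}=(-i)^jf^{(j)}(0)$, and $A=f''(0)$.

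### 4.2 The case of the torus

**Diagram technique.** Put $\Delta=1/\Sigma-1/(\Sigma+Q)$ on nonzero modes. It vanishes for $|k|\ge1/\ell$. Define

$$
\Phi_M(\ell)=\frac12\sum_{k\ne0}\log\Big(1+\frac Q\Sigma\Big)+\sum_\Gamma\frac{n^{1-h}}{|\mathrm{Aut}\,\Gamma|}\sum_{\rm momenta}\ \prod_{\rm vertices}(-L_j)\prod_{\rm lines}\Delta. \tag{28}
$$

Here $\Gamma$ runs over connected graphs with all valences $\ge3$ and with $h\le M$ loops. The lines carry nonzero momenta from $\Lambda^*$, conserved at the vertices.

*When $\log J_\ell+\Phi_M$ is differentiated by means of the flow equations, all terms with at most $M$ loops cancel.*

To see this, keep only the nonzero modes. By (5), the expression $\log\big(e^{(\partial_h,Q\partial_h)/2}Z_\ell\big)$ has zero derivative in $\ell$. This is an identity of formal power series in $Q$, in which $\dot Q$ and the $W_j$ are independent variables and the flow equations define $\dot W_j$. By Wick's theorem the expression is a sum over connected graphs with vertices $W_j$ and lines $Q$. Summing chains of two-valent vertices gives the lines $Q/(1-QG)=\Delta/G^2$ and the term $-\frac12\sum\log(1-QG)$. At zero source this is $\log J_\ell+\Phi_\infty$.

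Give $L_j$ the degree $j-2$, so that a graph with $h$ loops has degree $2h-2$. In each degree the identity is an identity of rational functions, so it holds without smallness of $Q$. The terms of (6) either preserve the degree or raise it by $2$. Hence the only terms which survive truncation are graphs with $M$ loops into which (6) has inserted one more loop.

**Removing the regulator.** Let $\delta=\alpha/100$, $\ell_0=N^{1-\delta}$ and $s=\ell/N$. By the Proposition and (25), on the torus $\Sigma(\ell_0,k)=A(k)+O(\ell_0^{-2-\alpha})$ for $|k|\le C/\ell_0$. Also $\dot\Sigma\prec\ell^{-3-2\alpha}$ for $|k|\le C/\ell$. Since $\ell_0^{-2-\alpha}\ll N^{-2}$, we have

$$
\Sigma(\ell,k)\ge c|k|^2\qquad\text{for }\ell_0\le\ell\le\ell_*,\quad 0<|k|\le C/\ell .
$$

In natural units a graph with $h$ loops has the prefactor $s^{d(h-1)}$ and $O(s^{-dh})$ terms. It has at most $3(h-1)$ lines, each of size $O(s^{-2})$. By (8), the surviving terms give

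$$
\ell\,\partial_\ell(\log J_\ell+\Phi_M)\prec s^{-d-6M}\ell^{-2\alpha M}.
$$

At $\ell_*$ we have $\Phi_M=0$ and $J_\ell=J$. Integrating, and using (4) and (19), we find

$$
\log J=-nf+\tfrac12\log\frac n{2\pi}+\Psi_M(\ell_0)+O(N^{d-\alpha M}),\qquad\Psi_M=\Phi_M-n(f_\ell-f)-\log\ell. \tag{29}
$$

By the Proposition, we may use the vertices of the infinite lattice in $\Psi_M(\ell_0)$.

**The expansion.** Substitute the expansions of Section 4.1 into $\Psi_M$. Expanding $1/\gamma_2$ around $1/A$ costs a factor $s^{-2}$ for each factor $\ell^{-1/2}$. So the terms of order $\mu\ge M$, together with the remainders, are $O(\ell^{-M+\epsilon}s^{-d-10M})$. At $\ell=\ell_0$ this is within the error of (29). Writing $\ell=sN$, the other terms take the form

$$
-\log N+\sum_{\mu<M}N^{-\mu}c_\mu(\Omega,s,\log N).
$$

A graph with $h$ loops contributes only to integer orders $\mu\ge d(h-1)$. Thus $c_\mu$ does not depend on $M>\mu$. It is a polynomial in $\log N$, continuous in $\Omega$ and smooth in $s$.

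We must remove the dependence on $s$. The formal series (25) satisfy (6) with integrals, whereas the cancellation above needs sums over $s\Omega^*$. At each order the integrands are smooth and compactly supported. By Poisson summation, the sums and the integrals differ by $O(s^K)$ for every $K$. The derivative of $-\log\ell$ in (29) accounts for the zero mode. All other factors in a graph are $O(s^{-C})$. Therefore $\partial_sc_\mu=O(s^K)$, and the limit

$$
\boxed{\ c_\mu(\Omega,\log N)=\lim_{s\to0}c_\mu(\Omega,s,\log N)\ } \tag{30}
$$

is attained with error $O(s^K)$, uniformly in $\Omega$. At $s=N^{-\delta}$ this error is negligible. Since $M$ is arbitrary, $\log J$ has an expansion to all orders. In particular $\sigma=f$.

**The determinant.** The term of order zero in $\Psi_M$ is

$$
\tfrac12\Big(\sum_{k\ne0}-n\int_k\Big)\log(1+Q/A)-\log\ell .
$$

Put $F_z=A^{-z}-(A+Q)^{-z}$ on $\mathbb R^d$; it has compact support. Apply Poisson summation to $(A+Q)^{-z}$ and continue analytically to $\operatorname{Re}z<d/2$. This gives

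$$
\zeta(z)=\Big(\sum_{k\ne0}-n\int_k\Big)F_z-\ell^{2z}+\ell^{2z}E(z),
$$

where $E$ is entire, $E(0)=0$, and $E=O(s^K)$ locally uniformly. Hence the term of order zero equals $\frac12\zeta'(0)+O(s^K)$. This proves (2).

**Correlators.** Apply the same argument to the Taylor coefficients of $\log\big(e^{(\partial_h,Q\partial_h)/2}Z_\ell\big)$ in the source. They are the graphs of (28) with $j$ external legs, each carrying $G/(1-QG)=1/\Sigma$. For $j=2$ the single line $1/\Sigma$ is included. At $\ell_*$ their sum is the correlator of (1).

The cancellation, the substitution of (25) and the limit (30) are unchanged. The error becomes $O(N^{C_j-\alpha M})$, with $C_j$ independent of $M$. A graph with $h$ loops starts at order $d(j-2)/2+dh$, so only trees contribute at the lowest order. In a tree, the limit $s\to0$ replaces each line by $1/A$ and each vertex by its lowest Taylor term. Lines with zero momentum are omitted, as in (28). This proves (3). Part (iii) follows from (27), (28) and (30), and the Theorem is proved. ∎

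### 4.3 The case of even potentials

Let $V$ be even and $d\le3$. Vertices of odd valence vanish, and $\Sigma$ is an even function. The only couplings of positive weight at most $d$ are among $g=g_{2,4}$ and $\sigma_4$, and they enter linearly.

Let $\Delta_0=1/A-1/(A+Q)$ and $I=\int_q\Delta_0\,q\otimes q$. Let $I_\Lambda$ be the same expression with $n^{-1}\sum_{q\neq0}$ in place of $\int_q$. To first order in these couplings, (6) and (19) give the corrections

$$
\delta\Sigma=g-\tfrac12\sigma_4[k,k,I],\qquad\delta f_\ell=-\tfrac12\int_q\Delta_0g+\tfrac18\sigma_4[I,I].
$$

The logarithm in (28) contributes $-\frac12\sum\Delta_0\,\delta\Sigma$. The figure-eight graph contributes $-\frac n8\sigma_4[I_\Lambda,I_\Lambda]$. After adding $-n\,\delta f_\ell$, the terms with $\sigma_4$ combine into $-\frac n8\sigma_4[I_\Lambda-I,I_\Lambda-I]$. Up to $O(N^{-d-1+\epsilon})$, the sum over $m$ in (2) is therefore

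$$
\boxed{\ -\frac12\sum\nolimits^{\rm reg}\frac{g(k)}{A(k)}-\frac1{8n}\sigma_4[T,T],\qquad T=\sum\nolimits^{\rm reg}\frac{k\otimes k}{A(k)}\ } \tag{31}
$$

Here $\sum^{\rm reg}$ is the limit of $\sum_{k\ne0}-n\int_k$ as the smooth cutoff $A\Delta_0$ is removed.

For $d=1$ we have $T=-1/\sigma_2$, and (31) becomes $-\sigma_4/(8\sigma_2^2n)$. In this case $J$ is, up to an exponential factor, the density at zero of a sum of $n$ independent variables. Our result agrees with its first Edgeworth correction.

### 4.4 The case of $d=2$

Take $V(u)=u_1^r+u_2^r$ with $r$ even, and identify $\mathbb R^2$ with $\mathbb C$. By the symmetry of the square, there are real numbers $\kappa>0$, $a$, $b$, $w_0$, $w$ such that

$$
\sigma(u)=\sigma(0)+\frac\kappa2|u|^2+\frac{a|u|^4+b\operatorname{Re}u^4}{24}+\dots,\qquad g(k)=w_0|k|^4+w\operatorname{Re}k^4.
$$

The symmetry $x\mapsto-x$ kills all couplings of odd weight, so only even powers of $1/N$ occur.

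Write $\Lambda=Le^{i\vartheta}(\mathbb Z+\tau\mathbb Z)$ and $y=\operatorname{Im}\tau$. In terms of the Eisenstein series $E_2$ and $E_4$, put

$$
X=e^{-2i\vartheta}\Big(\frac\pi3\,yE_2(\tau)-1\Big),\qquad Y=e^{-4i\vartheta}y^2E_4(\tau).
$$

Kronecker's limit formula gives $\det A_\Lambda=ny|\eta(\tau)|^4/\kappa$. By Mellin inversion, $\sum^{\rm reg}F$ is the value at $z=0$ of the continuation of $\sum_{k\neq0}F(k)|k|^{-z}$. The functional equation for these series gives

$$
\sum\nolimits^{\rm reg}1=-1,\quad\sum\nolimits^{\rm reg}|k|^2=0,\quad\sum\nolimits^{\rm reg}\frac{k^2}{|k|^2}=-\bar X,\quad\sum\nolimits^{\rm reg}\frac{k^4}{|k|^2}=\frac{8\pi^3}{15n}\bar Y.
$$

Inserting them into (31), we obtain

$$
\boxed{\ J_{n-1|r}(S)=\sqrt{\frac\kappa{2\pi}}\ \frac{e^{-n\sigma(0)}}{\sqrt y\,|\eta(\tau)|^2}\left(1-\frac{a(2+|X|^2)+3b\operatorname{Re}X^2}{24\kappa^2n}-\frac{4\pi^3w\operatorname{Re}Y}{15\kappa n}+O(n^{-2+\epsilon})\right)} \tag{32}
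$$

For comparison, the capillary wave model postulates $\sigma(u)=\kappa\sqrt{1+|u|^2}$. This corresponds to $a=-3\kappa$ and $b=w=0$. The correction in (32) then becomes $(2+|X|^2)/(8\kappa n)$, which is the two-loop formula of [4].

The leading shape dependence is hypergeometric. In terms of the modular invariant $\mathsf j$, near the cusp one has the classical identity $\eta^2=\mathsf j^{-1/12}\,{}_2F_1(\frac1{12},\frac5{12};1;1728/\mathsf j)$. In the variable $1-1728/\mathsf j$, this ${}_2F_1$ solves the Gauss equation which was found in [1] for $J_{2|4}$ and $J_{3|3}$.

## 5 Conclusion

For convex gradient actions, the non-Gaussian integral (1) is determined to any given order by finitely many numbers which do not depend on the torus:

| Order in $\log J$ | Term | Data needed from $V$ |
|---|---|---|
| $N^d$ | $-n\sigma(0)$ | $\sigma(0)$ |
| $\log N$ and $1$ | $\frac12\log\big(n/(2\pi\det A_\Lambda)\big)$ | $\sigma_2$ |
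| up to $N^{-d}$, for even $V$ and $d\le3$ | formula (31) | $\sigma_2,\ \sigma_4,\ g_{2,4}$ |
| $N^{-m}$ | diagrams with at most $1+m/d$ loops | couplings of weight $\le m$ |

When $V$ is a form of degree $r$, the action independence of [1] gives $\operatorname{vol}\{S\le1\}=J/\Gamma(1+(n-1)/r)$. So (2) also gives the complete asymptotics of these volumes.

The series (2) is asymptotic, and we make no claim about its convergence. The couplings are defined by limits and are not evaluated in closed form. We have not addressed the conjecture of [1] that $J_{n|r}$ is hypergeometric at finite $n$. Convexity is needed for the bounds of Section 3, and the diagram technique uses only those bounds. Extending the result to non-convex forms or to complex contours therefore calls for a substitute for (8) and for locality.
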